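\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,microtype}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\che}{\chi'_{\ell}}
\newcommand{\chtt}{\chi''_{\ell}}
\newcommand{\AT}{\mathrm{AT}'}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}

\title{List edge and list total colourings\\ with $\Delta+O(1)$ colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The List Total Colouring Conjecture is now known to fail in every degree at least three, which raises the question of how badly it can fail. We show that for simple graphs the gap is bounded. This follows from our main result: there is an absolute constant $C$ such that every simple graph of maximum degree $\Delta$ has list chromatic index at most $\Delta+C$. Thus the List Edge-Colouring Conjecture holds for simple graphs up to an additive constant. The same bound holds for the Alon--Tarsi number of the line graph.
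\end{abstract}

\section{Introduction}

Graphs are finite and simple; multigraphs may have parallel edges but no loops. We write $\Delta$ for the maximum degree. The \emph{chromatic index} $\chi'(G)$ is the least number of colours in a proper edge-colouring of $G$. The \emph{list chromatic index} $\che(G)$ is the least $k$ such that a proper edge-colouring can be chosen from any lists of $k$ colours given to the edges. If vertices are coloured too, and all adjacent or incident elements must differ, the corresponding parameters are the \emph{total chromatic number} $\chi''(G)$ and the \emph{list total chromatic number} $\chtt(G)$.

The List Total Colouring Conjecture asserted that $\chtt=\chi''$. Noel~\cite{Noel} found a cubic counterexample, and Cames van Batenburg, Goedgebeur, Mazzuoccolo and Negrini~\cite{CGMN} constructed infinitely many of each degree at least three. All these graphs have $\chtt=\chi''+1$. Both papers ask whether the gap can be larger, and point out that it is controlled by the following older conjecture (see~\cite[Problem~12.20]{JT}).

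\begin{conjecture}[List Edge-Colouring Conjecture]\label{conj:lecc}
Every multigraph $G$ satisfies $\che(G)=\chi'(G)$.
\end{conjecture}

Galvin~\cite{Galvin} proved the bipartite case. For an arbitrary graph, Conjecture~\ref{conj:lecc} and Vizing's theorem would give $\che\le\Delta+1$. Kahn~\cite{Kahn} showed that $\che\le\Delta+o(\Delta)$. The error term was reduced to $O(\Delta^{2/3}\sqrt{\log\Delta})$ by H\"aggkvist and Janssen~\cite{HJ} and to $\Delta^{1/2}(\log\Delta)^{O(1)}$ by Molloy and Reed~\cite{MR00}, and Molloy~\cite{Molloy} has announced $\Delta^{2/5}(\log\Delta)^{O(1)}$. In this paper we reduce it to a constant.

Order the edges of a multigraph $G$, give each edge $e$ a variable $x_e$, and put
$$
P_G=\prod_{v\in V(G)}P_{G,v},\qquad
P_{G,v}=\prod_{\substack{e<f\\ e,f\ni v}}(x_f-x_e).
$$
For a graph $G$, let $\AT(G)$ be the least $N$ such that $P_G$ does not lie in the ideal generated by the powers $x_e^N$ in the real polynomial ring. This is the Alon--Tarsi number of the line graph, and the theorem of Alon and Tarsi~\cite{AT} gives $\che(G)\le\AT(G)$. Our main result is as follows.

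\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every graph $G$ satisfies
$$\che(G)\le\AT(G)\le\Delta(G)+C.$$
\end{theorem}

In a total colouring we may colour the vertices first, greedily, which removes at most two colours from the list of each edge. Since $\chi''\ge\Delta+1$, it follows that no family of graphs violates the List Total Colouring Conjecture by an unbounded amount.

\begin{corollary}\label{cor:total}
Every graph $G$ satisfies
$$\chtt(G)\le\Delta(G)+C+2\le\chi''(G)+C+1.$$
\end{corollary}

This also extends to lists the bound $\chi''\le\Delta+O(1)$ of Molloy and Reed~\cite{MR98}.

The proof of Theorem~\ref{thm:main} has an algebraic and a combinatorial part. In Section~\ref{sec:algebra} we prove Proposition~\ref{prop:algebra}, which gives the bound for graphs that decompose in a certain way into bipartite graphs. It rests on the link between $P_G$ and signed counts of edge-colourings~\cite{Alon,EG}, and on a congruence of Glynn~\cite{Glynn}, which Jafari~\cite{Jafari} recently applied to complete graphs. To keep an unbounded number of bipartite graphs apart at a bounded cost, we adapt an idea of Janssen~\cite{Janssen} and H\"aggkvist and Janssen~\cite{HJ}, also used in~\cite[Section~4]{CGMN}: slight variations in the exponents can force a cyclic pattern. Section~\ref{sec:tools} supplies two tools for balancing, one of which depends on the recent proof of the Koml\'os conjecture~\cite{GFL,KL}. In Section~\ref{sec:decomposition} we use them to prove Proposition~\ref{prop:decomposition}, which provides the decomposition for every regular graph of large degree. Section~\ref{sec:final} lists what remains open.

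\section{From a decomposition to a list colouring}\label{sec:algebra}

We identify a set of edges with the subgraph it forms. For odd $m$, the complete graph on $I_m=\{0,\dots,m-1,\infty\}$ is partitioned by the perfect matchings
$$
\Phi_t=\bigl\{\{\infty,t\}\bigr\}\cup\bigl\{\{i,j\}: i\ne j,\ i+j\equiv2t \!\!\pmod m\bigr\},
\qquad 0\le t<m.
$$
Suppose that $V=V(G)$ is partitioned into sets $U,T,W$. We call the edges between $U$ and $W$ \emph{free}. A \emph{chain} is a sequence $B_0,\dots,B_{m-1}$ of edge-disjoint bipartite subgraphs, its \emph{blocks}, for which there is a map $\theta:V\to I_m$ such that $\{\theta(u),\theta(v)\}\in\Phi_t$ for every non-free edge $uv\in B_t$.

Let $G$ be $\Delta$-regular and let $c$ be a positive integer. A \emph{$c$-decomposition} of $G$ consists of positive integers $L,m,\kappa,h$ with
$$L\le c,\qquad m\text{ odd},\qquad \Delta=h+Lm\kappa,$$
a partition $V=U\cup T\cup W$, and a partition of $E(G)$ into
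\begin{itemize}
\item[(a)] $L$ chains of $m$ blocks each, every block having maximum degree at most $\kappa$;
\item[(b)] a bipartite subgraph $A$ of $G-W$ of maximum degree at most $h$;
\item[(c)] a subgraph $F_0$ of maximum degree at most $c$;
\item[(d)] a set $F_1$ of edges between $T$ and $W$, with exactly $h$ edges at each vertex of $W$ and at most one at each vertex of $T$;
\item[(e)] a set $F_2$ of free edges, with at most $c$ edges at each vertex of $U$.
\end{itemize}

\begin{proposition}\label{prop:algebra}
For every $c$ there is $C$ such that every $\Delta$-regular graph $G$ having a $c$-decomposition with $h\ge Cm$ satisfies $\AT(G)\le\Delta+C$.
\end{proposition}

We first treat a single bipartite graph. The sign $\sgn\phi$ of a proper edge-colouring $\phi$ of a multigraph $B$ by integers is the sign of $P_B$ at the point $x_e=\phi(e)$.

\begin{theorem}[Glynn~\cite{Glynn}]\label{thm:glynn}
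Let $p$ be prime and let $(\mu_{ij})$ be an $n\times n$ matrix of non-negative integers with all row and column sums $p-1$. The coefficient of $\prod X_{ij}^{\mu_{ij}}$ in $\det(X)^{p-1}$, multiplied by $\prod\mu_{ij}!$, is congruent to $(-1)^n$ modulo $p$.
\end{theorem}

\begin{corollary}\label{cor:glynn}
Let $B$ be a $k$-regular bipartite multigraph, where $k+1$ is prime. Then the sum of $\sgn\phi$ over the proper $k$-edge-colourings $\phi$ of $B$ is non-zero.
\end{corollary}

\begin{proof}
Number each side by $[n]$. On each side, $\phi$ gives a bijection $E(B)\to[n]\times[k]$, sending an edge to its end and its colour. Up to a sign independent of $\phi$, the sign of this bijection is the product of the signs of $P_{B,v}(\phi)$ over that side. Composing one bijection with the inverse of the other gives the disjoint union of the $k$ permutations of $[n]$ defined by the colour classes. So $\sgn\phi$ is a fixed sign times the product of the signs of these permutations. The sum is therefore, up to sign, the integer in Theorem~\ref{thm:glynn}, where $\mu_{ij}$ is the number of edges from $i$ to $j$.
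\end{proof}

Now fix a $c$-decomposition. By Schnirelmann's theorem~\cite{Schnirelmann}, every integer greater than one is a sum of boundedly many primes. Since $p=(p-1)+(2-1)$, there is an absolute constant $\nu$ such that every positive integer is a sum of at most $\nu$ numbers of the form $p-1$. Fix such sums for $\kappa$ and $h$, and use K\H{o}nig's edge-colouring theorem to split each block and the graph $A$ accordingly. For each $j$, the $j$th parts of the blocks of a chain again form a chain. List the resulting chains, of which there are at most $\nu c$, one after another, followed by the parts $A_1,A_2,\dots$ of $A$. This gives a sequence $H_1,\dots,H_b$ of bipartite graphs, with $b\le\nu(cm+1)$, such that
$$
\Delta(H_i)\le k_i,\qquad k_i+1\text{ is prime},\qquad \sum_i k_i=\Delta.
$$
Let $H=\bigcup_i H_i$, let $E_i$ be the set of non-free edges of $H_i$, and put $c_1=4\nu c+1$. The next lemma shows that bounded weights can single out the partition $(E_i)$.

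\begin{lemma}\label{lem:weights}
There is an integer function $s$ on $\bigcup_iE_i$, with $c_1<s\le2c_1$ on $A$ and $0\le s\le c_1$ elsewhere, that has the following property. If $(E_1',\dots,E_b')\ne(E_1,\dots,E_b)$ is a partition of $\bigcup_iE_i$ and $d_{E_i'}(v)=d_{E_i}(v)$ for all $i$ and $v$, then
$$\sum_i i\,s(E_i')<\sum_i i\,s(E_i).$$
\end{lemma}

\begin{proof}
For real $y$ define $g_y$ on $I_m$ by $g_y(\infty)=0$ and $g_y(j)=(y-j)/m$. If $\{j,j'\}\in\Phi_t$, then $g_y(j)+g_y(j')$ is strictly increasing in $y$, and belongs to $\{-1,0,1\}$ when $y=t$. For a non-free edge $uv$ in block $t$ of the $\ell$th chain, whose map is $\theta$, put
$$s(uv)=4\ell+g_t(\theta(u))+g_t(\theta(v)).$$
On $A_j$ put $s=c_1+j$.

For each $i<b$ we define a function $p$ on $V$. If $H_i$ is block $t$ of the $\ell$th chain, let $p(v)=2\ell+g_{t+1/2}(\theta(v))$, and note that $|p(v)-2\ell|<1$. If $H_i=A_j$, let $p$ be the constant $(c_1+j+\frac12)/2$. In both cases $s(uv)-p(u)-p(v)$ is negative on $E_1\cup\dots\cup E_i$ and positive on $E_{i+1}\cup\dots\cup E_b$. Hence $E_1\cup\dots\cup E_i$ is the unique subset of $\bigcup_jE_j$ of least $s$-weight among those with the same degrees. Summing over $i<b$ proves the lemma.
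\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:algebra}]
Choose $C\ge4c_1+2c$ so that $h\ge Cm$ implies $h/2\ge\max\{b,c_1\}$, and let $N=\Delta+4c_1$. The terms of $P_G$ of least total degree in the variables of $F_0$ add up to $\pm P_{F_0}P_{G-F_0}$ times a monomial in the other variables with exponents at most $2c$. All exponents in $P_{F_0}$ are less than $2c$. It thus suffices to prove $\AT(G-F_0)\le N$. Suppose that this fails.

\smallskip\noindent\emph{Making the parts regular.}
Add to $H$ a disjoint copy of itself. For every $i$ and $v\in V$, join $v$ to its copy by $k_i-d_{H_i}(v)$ parallel edges, except when $v\in W$ and $H_i$ is a part of $A$. This extends $H_i$ and its copy to a bipartite multigraph $H_i^*$, which is $k_i$-regular apart from isolated vertices. In $H^*=\bigcup_iH_i^*$, the vertices of $W$ and their copies have degree $\Delta-h$, and all other vertices have degree $\Delta$. Call the edges of $H^*$ outside $H$ \emph{new}.

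Each $w\in W$ meets $\Delta-h-d_H(w)\ge d_{F_2}(w)$ new edges. Identify the variables of the $F_2$-edges at $w$ with those of distinct new edges at $w$. For $v\in V$, let $Q_v$ be the Vandermonde product of the distinct variables of the edges of $H^*\cup F_1\cup F_2$ at $v$. It has at most $\Delta+c$ variables, and exactly $\Delta$ if $v\in W$. The polynomial $Q=\prod_{v\in V}Q_v$ is a multiple of $P_{G-F_0}$, so
\begin{equation}\label{eq:ideal}
Q\in\bigl(x_e^N: e\in H\cup F_1\cup F_2\bigr).
\end{equation}

Divide the colours $1,\dots,\Delta$ into consecutive intervals $K_1,\dots,K_b$ with $|K_i|=k_i$. Let $K_A$ be the set of $h$ colours belonging to the parts of $A$. A proper $\Delta$-edge-colouring of $H^*$ is \emph{admissible} if, for every $i$, the new edges of $H_i^*$ have colours in $K_i$. Fix a real $y>1$ and put
$$
\omega_e(x)=
\begin{cases}
x^{s(e)}&\text{if $e\in H$ is not free},\\
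\prod_{j\in[b]\setminus\{i\}}(x-y^j)&\text{if $e\in H_i$ is free},\\
1&\text{if $e$ is new}.
\end{cases}
$$
Let $\lambda_1,\dots,\lambda_\Delta$ be distinct non-zero reals, let $\pi(x)=\prod_a(x-\lambda_a)$, and write $\lambda_\phi$ for the point $x_e=\lambda_{\phi(e)}$. We claim that
\begin{equation}\label{eq:zero}
\sum_{\phi\text{ admissible}}P_{H^*}(\lambda_\phi)\prod_{e\in H^*}
\frac{\omega_e(\lambda_{\phi(e)})}{\lambda_{\phi(e)}^N\,\pi'(\lambda_{\phi(e)})}=0.
\end{equation}

\smallskip\noindent\emph{Proof of \eqref{eq:zero}.}
For $e\in H$ define a linear functional on polynomials in $x_e$ by
$$\mathcal L_e(g)=-\operatorname*{Res}_{x=0}\frac{g(x)\omega_e(x)}{x^N\pi(x)}.$$
It vanishes on multiples of $x^N$, and the residue theorem gives
\begin{equation}\label{eq:residue}
\mathcal L_e(g)=\sum_{a=1}^{\Delta}\frac{g(\lambda_a)\omega_e(\lambda_a)}{\lambda_a^N\pi'(\lambda_a)}
\qquad\text{if }\deg g+\deg\omega_e\le N+\Delta-2.
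\end{equation}
In $Q$, substitute arbitrary values from $\{\lambda_1,\dots,\lambda_\Delta\}$ for those variables of new edges that are not shared with $F_2$. We eliminate the variables of $H\cup F_1$ in three steps.

First apply $\mathcal L_e$ for every non-free $e\in H$. Since $\deg_{x_e}Q\le2\Delta+2c-2$ and $s(e)\le2c_1$, we may use~\eqref{eq:residue}. In each term of the resulting sum, all $\Delta$ edges of $H^*$ at a vertex $v\in T$ have values among the $\lambda_a$. Either two of these values coincide or every $\lambda_a$ occurs. In both cases, if $v$ meets $f\in F_1$ then $Q_v=\pm\pi(x_f)P_{H^*,v}$. Here and below the signs depend only on the order of the variables.

Next let $f_1,\dots,f_h$ be the edges of $F_1$ at $w\in W$. In the variable of $f_i$, divide by $\pi$ and take the coefficient of $x^{\Delta-i}$ in the power series at zero. This functional also vanishes on multiples of $x^N$. The divisions cancel the factors $\pi(x_f)$ just found, and taking the coefficients turns $Q_w$ into $\pm P_{H^*,w}$. Do this for every $w\in W$.

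The degree in the variable of a free edge $e\in H$ is now at most $2\Delta+c-h-2$, while $\deg\omega_e\le h/2$. So we can apply $\mathcal L_e$ to these edges and use~\eqref{eq:residue} again. For $u\in U$ we obtain, as before, $Q_u=\pm P_{H^*,u}P_{F_2,u}\prod_{f\in F_2,\,f\ni u}\pi(x_f)$ in every term. The outcome of the three steps is
$$
\pm\Psi\prod_{u\in U}P_{F_2,u}\prod_{f\in F_2}\pi(x_f),
$$
where
$$
\Psi=\sum_{\phi:E(H)\to[\Delta]}\ \prod_{v\in V}P_{H^*,v}\Big|_{x_e=\lambda_{\phi(e)}\ (e\in H)}\
\prod_{e\in H}\frac{\omega_e(\lambda_{\phi(e)})}{\lambda_{\phi(e)}^N\,\pi'(\lambda_{\phi(e)})}.
$$
By~\eqref{eq:ideal}, this outcome lies in the ideal $(x_f^N:f\in F_2)$. Each $\pi(x_f)$ is invertible modulo this ideal, and $\Psi\prod_{u}P_{F_2,u}$ has degree less than $\Delta+c\le N$ in each variable. Hence $\Psi=0$. So the sum defining $\Psi$ vanishes for every colouring of all the new edges. The other factors in~\eqref{eq:zero} depend only on that colouring, and~\eqref{eq:zero} follows.

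\smallskip\noindent\emph{Separating $A$.}
Regard~\eqref{eq:zero} as an identity of rational functions in the $\lambda_a$, and replace $\lambda_a$ by $z\lambda_a$ for $a\in K_A$. We compute the degree in $z$ of the term of $\phi$. Let $A_\phi$ be the set of edges of $H$ with a colour in $K_A$, and let $j_v$ be the number of edges of $H^*$ at $v$ with such a colour. A vertex $v$ of degree $d$ in $H^*$ contributes $j_v(2d-j_v-1)/2$. An edge $e$ contributes $\deg\omega_e-N-\Delta+1$ if its colour is in $K_A$, and $-h$ otherwise. For every vertex $v\notin W$ of $H^*$, the number $j_v$ is independent of $\phi$. Sharing the contribution $h-N-\Delta+1$ of each edge coloured from $K_A$ between its two ends, we find that the degree is a constant plus
\begin{equation}\label{eq:degree}
\sum_{e\in A_\phi}\deg\omega_e-\sum_{w\in W}\frac{j_w}{2}(h+j_w+N-\Delta)
\le\sum_{e\in A_\phi}\Bigl(\deg\omega_e-\frac h2|e\cap W|\Bigr).
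\end{equation}
Equality holds when $A_\phi=A$. Moreover, $A_\phi$ and $A$ have the same degrees on $V\setminus W$, and
$$\deg\omega_e-\frac h2|e\cap W|-\frac{2c_1+1}{4}|e\setminus W|$$
is positive on $A$ and negative on the other edges of $H$. Thus the right side of~\eqref{eq:degree} is less than $s(A)$ whenever $A_\phi\ne A$.

If $A_\phi=A$, the set of colours at each vertex does not depend on $\phi$. The corresponding terms of~\eqref{eq:zero} therefore sum to a fixed non-zero rational function times
$$
\Theta=\sum_{\phi\text{ admissible},\ A_\phi=A}\sgn\phi\prod_{e\in H}\omega_e(\lambda_{\phi(e)}).
$$
The polynomial $\Theta$ is homogeneous of degree $s(A)$ in the variables $\lambda_a$ with $a\in K_A$. If it were non-zero, the terms with $A_\phi\neq A$, which have lower degree in $z$, could not cancel it. So $\Theta$ is the zero polynomial.

\smallskip\noindent\emph{Separating all the parts.}
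In $\Theta$, substitute $\lambda_a=y^i$ for $a\in K_i$. A term survives only if every free edge of each $H_i$ has its colour in $K_i$, and then the free edges contribute a common non-zero factor. For a surviving $\phi$, let $E_i^\phi$ be the set of non-free edges of $H$ with a colour in $K_i$. It has the same degrees as $E_i$, and
$$\sum_{\phi\text{ surviving}}\sgn\phi\cdot y^{\sum_i i\,s(E_i^\phi)}=0.$$
This holds for all $y>1$, so it is a polynomial identity. By Lemma~\ref{lem:weights}, the coefficient of $y^{\sum_i i\,s(E_i)}$ is the signed count of the colourings in which each $H_i^*$ uses the colours of $K_i$. Since the $K_i$ are intervals, this is, up to sign, the product of the signed counts for the multigraphs $H_i^*$. It is non-zero by Corollary~\ref{cor:glynn}, a contradiction.
\end{proof}

\section{Two tools for balancing}\label{sec:tools}

The Koml\'os conjecture was proved by Guo, Fang and Lu~\cite{GFL}. We quote it with the constant from the elementary proof of Karingula and Lovett~\cite{KL}.

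\begin{theorem}[\cite{GFL,KL}]\label{thm:komlos}
For any vectors $v_1,\dots,v_n\in\R^d$ with $\|v_i\|_2\le1$, there are signs $\varepsilon_i\in\{-1,1\}$ such that $\|\sum_i\varepsilon_iv_i\|_\infty\le36$.
\end{theorem}

Our first tool follows by standard arguments (see~\cite{LSV,DS}).

\begin{lemma}\label{lem:round}
Let $Y_1,\dots,Y_n$ be random vectors, each with at most $k$ possible values, where $k\ge2$, all of Euclidean norm at most one. One can choose a possible value $y_i$ of each $Y_i$ so that $\|\sum_i(y_i-\Ex Y_i)\|_\infty=O(\log k)$.
\end{lemma}

\begin{proof}
Suppose first that $Y_i$ equals $y_i^1$ with probability $p_i$ and $y_i^0$ otherwise. By approximation, we may assume that all $p_i$ are multiples of $2^{-j}$. Apply Theorem~\ref{thm:komlos} to the vectors $(y_i^1-y_i^0)/2$ for which $2^jp_i$ is odd, and add $\varepsilon_i2^{-j}$ to these $p_i$. All $p_i$ become multiples of $2^{1-j}$, and $\sum_i\Ex Y_i$ moves by at most $72\cdot2^{-j}$ in each coordinate. Repeating this makes every $p_i$ zero or one, with total error at most $72$. In general, name the values by binary strings of length $\lceil\log_2k\rceil$ and fix one digit at a time, applying the first case to the conditional expectations.
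\end{proof}

We use the lemma to fix a set of random choices while \emph{recording} a bounded number of families of sums. We say that a family has \emph{norm} $a$ if each outcome of each single choice contributes to it a vector of Euclidean norm at most $a$. By rescaling the families separately, we can make the choices so that every sum in a family of norm $a$ is within $O(a\log k)$ of its expectation.

The second tool corrects errors at the vertices by changing edge weights slightly. What it leaves uncorrected is governed by averages over sets of size $\Omega(\Delta)$.

\begin{lemma}\label{lem:route}
Let $\Delta$ be large and $D\ge1$. Let $\mathcal N$ be a bipartite graph with parts $U'$ and $W'$, whose degrees are $\Theta(D)$ on $U'$ and $\Omega(\Delta)$ on $W'$. There are matrices $S$ and $R$, with columns indexed by $U'$, such that
\begin{itemize}
\item $S$ is non-negative and has column sums at most one;
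\item the columns of $R$ have Euclidean norm at most $\Delta^{-2}$;
\item for every $b\in\R^{U'}$ there is $f:E(\mathcal N)\to\R$ that sums to zero at each vertex of $W'$ and satisfies $\|f\|_\infty=O(\|b\|_\infty\log^2\Delta/D)$ and
$$
\Bigl|b(u)-\sum_{w\sim u}f(uw)\Bigr|=O\bigl(\|Sb\|_\infty/\Delta+\|Rb\|_\infty\bigr)\qquad(u\in U').
$$
\end{itemize}
The implied constants in the conclusion depend only on those in the hypothesis.
\end{lemma}

\begin{proof}
Put $c_{uw}=1/d(u)$ on edges and $c_{uw}=0$ otherwise, and let $c_w=\sum_uc_{uw}=\Omega(\Delta/D)$. The matrix
$$M(u,v)=\sum_{w\in W'}c_{uw}c_{vw}/c_w\qquad(u,v\in U')$$
is symmetric and stochastic, with entries $O(1/\Delta)$. Say that a vector has \emph{cost} at most $\alpha$ if it has the form $u\mapsto\sum_vM(u,v)\psi(u,v)$ with $\psi$ antisymmetric and $|\psi|\le\alpha$. For such a vector, the function
$$f(uw)=\sum_v\psi(u,v)c_{uw}c_{vw}/c_w$$
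is $O(\alpha/D)$, sums to zero at each $w$, and has the given vector as its sums on $U'$. It therefore suffices to approximate $b$ by a vector of cost $O(\|b\|_\infty\log^2\Delta)$.

We find expanding sets by maximising a density, in the manner of~\cite{KS}. Write $\delta(X)=|X|^{-1}\sum_{u,v\in X}M(u,v)$, and call $X\subseteq U'$ \emph{dense} if $0<|X|\le\Delta^5$ and $\delta(X)\ge1/16$. Let $\eta=1/(160\log_2\Delta)$. Inside a dense set choose a non-empty $Y$ maximising $\delta(Y)-\eta\log_2|Y|$. Then $\delta(Y)\ge1/32$, so $|Y|=\Omega(\Delta)$. If $Y=Y_1\cup Y_2$ is a partition with $0<|Y_1|\le|Y_2|$, then $\delta(Y_1)\le\delta(Y)-\eta$ and $\delta(Y_2)\le\delta(Y)$, whence
$$\sum_{u\in Y_1,\,v\in Y_2}M(u,v)\ge\eta|Y_1|/2.$$
By the max-flow min-cut theorem, every vector $z$ supported on $Y$ with sum zero has cost at most $2\|z\|_\infty/\eta$. Remove $Y$, call it a \emph{cluster}, and repeat until the remaining set $U_0$ has no dense subset.

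Let $M_0$ be the restriction of $M$ to $U_0\times U_0$. Any $X\subseteq U_0$ with $|X|\le\Delta^5$ can be ordered so that the upper triangular part of $M$ on $X$, including the diagonal, has row sums at most $1/16$. Its column sums are at most one, so its operator norm is at most $1/4$. Thus $M$ restricted to $X\times X$ has operator norm at most $1/2$. Given $z\ge0$ on $U_0$ with $\|z\|_1\le1$, apply this to the set $X$ on which $z$ or $M_0z$ exceeds $2\Delta^{-5}$. Outside $X$ both vectors have norm at most $\sqrt2\Delta^{-5/2}$, so
$$\|M_0z\|_2\le\tfrac12\|z\|_2+3\Delta^{-5/2}.$$
With $J=\lceil3\log_2\Delta\rceil$, the columns of $M_0^J$ consequently have norm at most $\Delta^{-2}$.

Let $\widetilde M$ be the column-stochastic matrix of the walk that follows $M$ while in $U_0$ and stays put once it is in a cluster. Then $b-\widetilde Mb=z-Mz$, where $z=b\mathbf 1_{U_0}$, and taking $\psi(u,v)=z(u)-z(v)$ shows that this has cost at most $2\|b\|_\infty$. A step of the walk does not increase the maximum norm on $U_0$. Hence $b-\widetilde M^Jb$ has cost at most $2J\|b\|_\infty$, and $\|\widetilde M^Jb\|_\infty\le(J+1)\|b\|_\infty$. At a further cost of $O(J\|b\|_\infty/\eta)$, replace $\widetilde M^Jb$ on each cluster by its average there. Let $R$ consist of the rows of $\widetilde M^J$ indexed by $U_0$, and let $S$ have one row for each cluster $Y$, namely the sum of the rows of $\widetilde M^J$ indexed by $Y$. The vector that remains equals $Rb$ on $U_0$ and $(Sb)_Y/|Y|$ on $Y$, as required.
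\end{proof}

\section{A decomposition of every regular graph}\label{sec:decomposition}

\begin{proposition}\label{prop:decomposition}
There is an absolute constant $c$ such that, for all sufficiently large $\Delta$, every $\Delta$-regular graph has a $c$-decomposition with $m\ge\Delta^{0.001}-1$ and $h\ge m^2$.
\end{proposition}

In this section $G$ is $\Delta$-regular, $\Delta$ is large, and all asymptotic estimates are uniform in $G$. Let $q$ be the power of two with $\Delta^{0.001}\le q<2\Delta^{0.001}$, and set
$$r=10^5,\qquad m=q-1,\qquad D=\Delta^{0.55}.$$
Choose integers $h$ and $\kappa$ with $m^2\le h<m^2+18rm$ and $\Delta=h+18rm\kappa$, and put $d=18m\kappa$. We first split $G$ into $r$ almost regular layers of small chromatic number, and then split each layer into $18$ chains.

\begin{lemma}\label{lem:layers}
There are a partition $V=U\cup T\cup W$, a partition of $W$ into sets $W_j',W_j''$ $(j\in[r])$, and a partition of $E(G)$ into $A,F_1,G_1,\dots,G_r$, such that $A$ and $F_1$ satisfy \textup{(b)} and \textup{(d)}, and the following hold with $W_j=W_j'\cup W_j''$.
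\begin{itemize}
\item Every vertex has $O(\Delta^{0.6})$ neighbours outside $U$.
\item Each $G_j$ has a proper vertex $q$-colouring, and all its degrees are $d+O(1)$.
\item In $G_j$, all neighbours of $W_j$ lie in $U$, and every vertex of $U$ has $\Theta(D)$ neighbours in each of $W_j'$ and $W_j''$.
\end{itemize}
\end{lemma}

\begin{proof}
Place each vertex independently in $T$ with probability $\Delta^{-0.4}$, in each of the $2r$ sets $W_j',W_j''$ with probability $D/\Delta$, and otherwise in $U$. Call these sets \emph{classes}. Take also a uniformly random bipartition of $V$. By Chernoff's bound and the Lov\'asz Local Lemma, we may assume that the number of neighbours of each vertex in each class other than $U$ is within $\Delta^{0.31}$ of its expectation, and that each vertex has $\Delta/2+O(\Delta^{0.6})$ neighbours on either side of the bipartition.

Each vertex of $W$ has $\Theta(\Delta^{0.6})$ neighbours in $T$, and each vertex of $T$ has $O(D)$ neighbours in $W$. As $hD=o(\Delta^{0.6})$, Hall's theorem gives $F_1$. To obtain $A$, select each edge of $G-W$ that crosses the bipartition with probability $2(h-c_0)/\Delta$, where $c_0$ is a large constant. The expected degrees outside $W$ are $h-c_0+o(1)$, so Lemma~\ref{lem:round} gives an outcome with these degrees between $h-O(1)$ and $h$. From now on we work in $G'=G-A-F_1$. Its degrees are $rd+O(1)$, and the above numbers of neighbours have changed by $O(h)$.

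Let $X=T\cup W$. Take $r$ independent random vertex colourings $\gamma_1,\dots,\gamma_r$, in which the vertices of $U$ choose uniformly from $q/2$ colours and those of $X$ from $q/2$ other colours. Call an edge $e$ \emph{inner} if it lies inside $U$ or inside $X$. For such an edge, let $(\bar x_j(e))_{j\in[r]}$ be the uniform distribution on the indices $j$ with $e\cap W_j=\emptyset$. Let $(x_j(e))_{j\in[r]}$ be uniform on those of these indices for which $\gamma_j$ distinguishes the ends of $e$. If there are none, call $e$ \emph{bad} and put $x_j(e)=\bar x_j(e)$. By symmetry, $\xi_j(e)=x_j(e)-\bar x_j(e)$ has mean zero, even given the colours of one end of $e$. Define
$$b_j(v)=\sum_{e\ni v,\ e\text{ inner}}\bigl(x_j(e)-1/r\bigr),$$
and write $d_X(v)$ and $d_U(v)$ for the numbers of neighbours in $X$ and $U$. We claim that the colourings can be chosen so that no edge is bad and, for all $j$,
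\begin{align}
\Bigl|\sum_{e\ni v,\ e\text{ inner}}\xi_j(e)\Bigr|&\le
\begin{cases}\Delta^{0.51}&(v\in U),\\ \Delta^{0.31}&(v\in X),\end{cases}\label{eq:local}\\
\Bigl|\sum_{u\in U,\ u\sim z}\frac{b_j(u)}{d_X(u)}\Bigr|&\le\Delta^{0.4}\qquad(z\in X).\label{eq:second}
\end{align}
Each requirement depends only on the colours within distance two of one vertex, so it shares variables with $O(\Delta^5)$ others. By the Local Lemma, it is enough that each fails with probability at most $\Delta^{-20}$. An edge is bad with probability at most $(2/q)^{r-2}$. For~\eqref{eq:local}, condition on the colours of $v$ and use Hoeffding's inequality.

Multiplied by $\Delta^{0.6}$, the sum in~\eqref{eq:second} becomes $Y=\sum_ec_e\xi_j(e)$, where $|c_e|\le3$ and $e$ runs over the edges inside $U$ that contain a neighbour of $z$. In the expansion of $\Ex Y^{2r}$, a sequence of $2r$ edges contributes zero if some vertex occurs in it exactly once. Any other sequence spans $n\le2r$ vertices, and there are $O(\Delta^n)$ sequences for a given $n$, because each component contains a neighbour of $z$. A spanning forest of the sequence has at least $n/2$ edges. The product of the $\xi_j(e)$ vanishes unless the ends of each forest edge agree in some colouring, which has probability at most $(2r/q)^{n/2}$. Hence $\Ex Y^{2r}=O(\Delta^{2r}q^{-r})$, and $\Pr(|Y|>\Delta)=O(q^{-r})$. This proves the claim.

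For $z\in X$ and for an edge $uz$ with $u\in U$, put
$$
b_j'(z)=b_j(z)-\sum_{v\in U,\ v\sim z}\frac{b_j(v)}{d_X(v)},\qquad
x_j(uz)=\frac1r-\frac{b_j(u)}{d_X(u)}-\frac{b_j'(z)}{d_U(z)}.
$$
Then $x_j(uz)=1/r+o(1)$ and $\sum_jx_j(uz)=1$. The sum of $x_j$ over the edges at $z\in X$ is exactly $d_{G'}(z)/r$. At $u\in U$ it is
\begin{equation}\label{eq:layerload}
\frac{d_{G'}(u)}{r}-\sum_{z\in X,\ z\sim u}\frac{b_j'(z)}{d_U(z)}.
\end{equation}
The value $\bar x_j(e)$ depends only on the classes of the ends of $e$. In the definition of $b_j(z)$, replace $x_j$ by $\bar x_j$, and the number of neighbours of $z$ in each class by its original expectation. Denote the result by $\beta_{j0}$ for $z\in T$ and by $\beta_{ji}$ for $z\in W_i$. These numbers are $O(\Delta^{0.6})$, sum to zero over $j$, and are invariant under simultaneous permutations of the indices in $[r]$. Therefore $\beta_{j0}=0$ and $\sum_{i\in[r]}\beta_{ji}=0$. By~\eqref{eq:local} and~\eqref{eq:second}, we have $b_j'(z)/d_U(z)=\beta_{ji}/\Delta+O(\Delta^{-0.6})$ for the appropriate $i$. Since $u$ has $2D+O(\Delta^{0.31})$ neighbours in each $W_i$ and $O(\Delta^{0.6})$ in $X$, the sum in~\eqref{eq:layerload} is $O(1)$.

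Finally, let each edge $e$ choose layer $j$ with probability $x_j(e)$. Apply Lemma~\ref{lem:round}, recording the number of edges in each layer from each vertex to each class. This family has norm $\sqrt2$, so the errors are $O(1)$ and the layers $G_j$ have the stated properties.
\end{proof}

\begin{lemma}\label{lem:chains}
The edges of each $G_j$ can be partitioned into $18$ chains of $m$ blocks of maximum degree at most $\kappa$, a graph of maximum degree $O(1)$, and a set of edges between $U$ and $W_j$ with $O(1)$ edges at each vertex of $U$.
\end{lemma}

\begin{proof}
We work inside $G_j$. Call the vertices of $W_j$ \emph{hubs}, and put $Z=V\setminus(U\cup W_j)$. The edges at hubs, which are all free, are \emph{hub edges}; the others are \emph{ordinary}. Hub edges will serve to correct errors, and until the last step each is divided fractionally, with total weight one. The \emph{load} of a vertex in a part is the total weight of its edges in that part. Let $S$ and $R$ be given by Lemma~\ref{lem:route} for the graph of hub edges, and extend them by zero columns outside $U$.

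\smallskip\noindent\emph{Step 1: labels.}
Take a proper colouring $\gamma:V\to\F_q$. Every non-hub $v$ will receive a \emph{label} $\theta(v)\in\F_q^3$ whose coordinates sum to $\gamma(v)$. Identify $I_m$ with $\F_q$ by any bijection. There are $3m$ \emph{cells} $\Gamma=(i,t)$, with $i\in[3]$ and $0\le t<m$. An ordinary edge $uv$ is \emph{eligible} for $(i,t)$ if $\{\theta_i(u),\theta_i(v)\}\in\Phi_t$.

For $\delta\in\F_q^3$ with coordinate sum $1$, define a distribution $(\rho_i(\delta))_{i\in[3]}$ as follows. If $\delta$ is a permutation of $(1,y,y)$ with $y\notin\{0,1\}$, give probability $\frac13-\frac1{3m}$ to the coordinate equal to $1$, and $\frac13+\frac1{6m}$ to each of the others. Otherwise take the uniform distribution on the non-zero coordinates. As the characteristic is two, the sum of $\rho_i(\delta)$ over all $\delta$ with $\delta_i=a$ is
$$
\frac{q+2}{3}-\frac{q-2}{3m}\quad\text{if }a=1,
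\qquad\text{and}\qquad
\frac{q+1}{3}+\frac{1}{3m}\quad\text{if }a\notin\{0,1\}.
$$
Both numbers equal $q^2/(3m)$. For an ordinary edge $uv$ let
$$\delta=\frac{\theta(u)-\theta(v)}{\gamma(u)-\gamma(v)},$$
and put $x_\Gamma(uv)=\rho_i(\delta)$ if $uv$ is eligible for $\Gamma=(i,t)$, and $x_\Gamma(uv)=0$ otherwise. These weights depend only on the two labels, sum to one, and are at least $1/4$ on the eligible cells. By the computation above, $\xi_\Gamma(uv)=x_\Gamma(uv)-1/(3m)$ has mean zero if one end has a fixed label and the other chooses uniformly among its $q^2$ labels. Let $b_\Gamma(v)$ be the sum of $\xi_\Gamma$ over the ordinary edges at $v$.

We label one colour class of $\gamma$ at a time, applying Lemma~\ref{lem:round} to uniformly random labels. We record three families:
\begin{itemize}
\item for each vertex and each label, the number of its neighbours having that label;
\item the same numbers for the vertices outside $U$ only;
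\item for each vertex, each label and each row $Y$ of $S$, the sum of $S(Y,u)$ over its neighbours $u$ having that label.
\end{itemize}
They have norms $\sqrt\Delta$, $O(\Delta^{0.3})$ and $\sqrt\Delta$, so the errors are at most $\Delta^{0.501}$, $\Delta^{0.301}$ and $\Delta^{0.501}$. For $v$ in the current colour class, let
$$a_{v,\Gamma}=\sum_{u}\xi_\Gamma(uv)(\mathbf 1_u+\mathbf 1_v),$$
where $u$ runs over the neighbours of $v$ already labelled. This vector is a function of $\theta(v)$ with mean zero, $\|a_{v,\Gamma}\|_1\le2\Delta$, and in the end $b_\Gamma=\sum_va_{v,\Gamma}$. As two further families we record the vectors $\sum_vSa_{v,\Gamma}$ and $\sum_vRa_{v,\Gamma}$ for all $\Gamma$.

To bound their norms, fix any label for $v$. The function $\xi_\Gamma(uv)$ of $\theta(u)$ sums to zero over the labels of each earlier colour. So the first and third families, recorded for the earlier colours, give
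$$
\Bigl|\sum_u\xi_\Gamma(uv)\Bigr|,\ \ \Bigl|\sum_uS(Y,u)\xi_\Gamma(uv)\Bigr|\ \le\ q^3\Delta^{0.501}\le\Delta^{0.51}.
$$
Thus $\|Sa_{v,\Gamma}\|_\infty\le2\Delta^{0.51}$. Together with $\|Sa_{v,\Gamma}\|_1\le2\Delta$, this yields $\|Sa_{v,\Gamma}\|_2\le2\Delta^{0.755}$. Also $\|Ra_{v,\Gamma}\|_2\le2/\Delta$. Allowing for $3m$ cells and $q$ colour classes costs a factor $O(q^{3/2}\log q)$. The same cancellation over labels bounds $b_\Gamma$ itself through the first two families. Altogether,
\begin{equation}\label{eq:cellerrors}
\begin{gathered}
\|Sb_\Gamma\|_\infty=O(\Delta^{0.8}),\qquad \|Rb_\Gamma\|_\infty=O(\Delta^{-0.2}),\\
\|b_\Gamma\|_\infty=O(\Delta^{0.51}),\qquad |b_\Gamma(z)|=O(\Delta^{0.31})\quad(z\in Z).
\end{gathered}
\end{equation}
A vertex outside $U$ has no hub as a neighbour, and each colour has exactly one label with two prescribed coordinates. The second family therefore also gives:
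\begin{itemize}
\item[$(*)$] every vertex outside $U$ has $(1+o(1))d/q^2$ neighbours with any two prescribed coordinates of the label.
\end{itemize}

\smallskip\noindent\emph{Step 2: cells.}
Use Lemma~\ref{lem:round} to assign each ordinary edge $e$ to a cell, with probabilities $x_\Gamma(e)$. Record the degree vectors of the cells, their images under $S$ and $R$, and the number of edges in each cell from each $z\in Z$ to vertices of each label. The errors are $O(\Delta^{-2})$ for the images under $R$ and $O(1)$ otherwise. So~\eqref{eq:cellerrors} still holds when $b_\Gamma$ is redefined with these assignments in place of the weights $x_\Gamma(e)$. Note that $\sum_\Gamma b_\Gamma=0$.

For all cells but one, let $f_\Gamma$ be given by Lemma~\ref{lem:route} for the restriction of $b_\Gamma$ to $U$. For the last cell, define $f_\Gamma$ by $\sum_\Gamma f_\Gamma=0$. Give each hub edge $e$ the weight $1/(3m)-f_\Gamma(e)$ in $\Gamma$. By~\eqref{eq:cellerrors},
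$$\|f_\Gamma\|_\infty=O(m\Delta^{-0.04}\log^2\Delta)=o(1/m),$$
and the error left at each vertex of $U$ is $O(m\Delta^{-0.2})=o(1/m)$. Since the degrees in $G_j$ are $18m\kappa+O(1)$, every vertex of $U\cup W_j$ now has load $6\kappa+O(1/m)$ in every cell.

\smallskip\noindent\emph{Step 3: blocks.}
We divide each cell $(i,t)$ separately into six bipartite blocks. Give the elements of $\F_q$ \emph{types} $\tau=(\tau_1,\tau_2)\in\{-1,1\}^2$, using each type $q/4$ times, so that partners in $\Phi_t$ have types $\tau$ and $-\tau$. A non-hub $v$ inherits the type of $\theta_i(v)$. Every hub will be given a \emph{state}, which is one of the $36$ vectors $\sigma\in\{-1,1\}^6$ that are non-constant on both $\{1,2,3\}$ and $\{4,5,6\}$. Block $k$ \emph{accepts} an edge from a hub in state $\sigma$ to a vertex of type $\tau$ if $k\le3$ and $\sigma_k=\tau_1$, or if $k\ge4$ and $\sigma_k=\tau_2$. The hub edges accepted by a block, together with all eligible ordinary edges, form a bipartite graph: the side of a non-hub is $\tau_1$ or $\tau_2$ respectively, and the side of a hub is $-\sigma_k$.

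Consider one hub, and let $\ell_\tau$ be the fraction of its load in the cell that goes to type $\tau$. By $(*)$, $\ell_\tau=1/4+o(1)$. For a state $\sigma$, put
$$
\alpha_1=\frac{\sigma_1+\sigma_2+\sigma_3}{6},\qquad
\alpha_2=\frac{\sigma_4+\sigma_5+\sigma_6}{6},\qquad
\bar\alpha_n=\frac12\sum_\tau\tau_n\ell_\tau\quad(n=1,2),
$$
$$
z_\tau=\frac{\ell_\tau}{2}+\frac{\tau_1(\alpha_1-\bar\alpha_1)}{4}-\frac{\tau_2(\alpha_2-\bar\alpha_2)}{4}.
$$
As $\alpha_n=\pm1/6$ and $\bar\alpha_n=o(1)$, both $z_\tau$ and $\ell_\tau-z_\tau$ are at least $1/24-o(1)$. In state $\sigma$, an edge to type $\tau$ shares the fraction $z_\tau/\ell_\tau$ of its weight equally among the accepting blocks in $\{1,2,3\}$, and the rest equally among those in $\{4,5,6\}$. Its weight in every accepting block is $\Theta(1/m)$. The identities
$$
\sum_\tau z_\tau=\frac12,\qquad \sum_\tau\tau_1z_\tau=\alpha_1,\qquad \sum_\tau\tau_2(\ell_\tau-z_\tau)=\alpha_2
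$$
show that each block receives exactly one sixth of the load of the hub.

Make the state random by choosing $\alpha_1,\alpha_2\in\{\pm1/6\}$ independently with means $\bar\alpha_1,\bar\alpha_2$, and then choosing uniformly among the states with these values. Every state has probability $1/36+o(1)$. Since $\Ex z_\tau=\ell_\tau/2$, each edge gives one sixth of its weight to each block in expectation. Let each ordinary edge of the cell choose a block uniformly. Every vertex of $U$ then has expected load $\kappa+O(1/m)$ in every block.

We fix these choices in two rounds, maintaining the last estimate. The first round fixes the ordinary edges and the states on $W_j'$, and its \emph{helpers} are the hubs of $W_j''$. The second fixes the states on $W_j''$, and its helpers are the hubs of $W_j'$. For each type $\tau$ and each $k\in\{2,\dots,6\}$, choose a state $\sigma^{\tau,k}$ in which blocks $1$ and $k$ both accept type $\tau$. Let $\mathcal N_{\tau,k}$ consist of the edges between the vertices of $U$ of type $\tau$ and the helpers at which $\sigma^{\tau,k}$ currently has positive probability. In the first round Lemma~\ref{lem:route} applies to these $20$ graphs, by $(*)$ and Lemma~\ref{lem:layers}. To ensure that it applies in the second, we record in the first round the number of neighbours in $W_j'$ of each $u\in U$ that take each state. This family has norm $\sqrt\Delta$, so the numbers are $\Theta(D)$. We also record in the first round the number of edges in each block from each $z\in Z$ to vertices of each label, with errors $O(1)$.

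In both rounds, record the load vectors of the six blocks on $U$, and the images of their restrictions under the matrices $S$ and $R$ of each $\mathcal N_{\tau,k}$. A hub contributes $O(1/m)$ to the loads of at most $\Delta$ vertices, and an ordinary edge contributes one to at most two. These three families thus have norms
$$O(\sqrt\Delta/m),\qquad O(\Delta/m),\qquad O(1/(m\Delta)).$$
Let $b_k\in\R^U$ be the change that the round makes in the expected loads of block $k$, so that $\sum_kb_k=0$. For each $\tau$ and $k\ge2$, Lemma~\ref{lem:route} gives a function $f$ on $\mathcal N_{\tau,k}$, with $\|f\|_\infty=o(1/m)$, whose sums approximate $b_k$ to within $O(1/m)$ at the vertices of type $\tau$. In the state $\sigma^{\tau,k}$ of each helper $w$ in $\mathcal N_{\tau,k}$, move the weight $f(uw)/p_w$ of $uw$ from block $k$ to block $1$, where $p_w=\Omega(1)$ is the current probability of that state. The weights in accepting blocks remain $\Theta(1/m)$, and the loads of the hubs do not change. The expected loads on $U$ return to $\kappa+O(1/m)$; for block $1$ this follows from $\sum_kb_k=0$.

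After both rounds, in all cells, we have $18m$ blocks. In each of them, the vertices of $U\cup W_j$ have load $\kappa+O(1/m)$, and those of $Z$ have degree $\kappa+O(\Delta^{0.31})$. Hub edges supply $\Omega(D/m)$ of the load of each $u\in U$ in each block.

\smallskip\noindent\emph{Step 4: the degrees on $Z$.}
Each $z\in Z$ has total degree $18m\kappa+O(1)$. We can therefore bring its degree in every block down to at most $\kappa$ by $O(m\Delta^{0.31})$ \emph{moves}. A move transfers one edge at $z$ between two specified blocks, except that $O(1)$ moves discard an edge from a specified block. By replacing a transfer with two transfers through a third block, we may assume that each goes from a cell $(i,t)$ to a cell $(i',t')$ with $i'\ne i$.

By $(*)$, there are $(1+o(1))d/q^2$ edges at $z$ eligible for both cells. By the counts recorded in Steps~2 and~3, $\Omega(\Delta/q^2)$ of them lie in the specified source block, and all but $O(\Delta^{0.6})$ of these end in $U$. So every move, including a discarding one, has $\Omega(\Delta/q^2)$ candidate ends in $U$. A vertex of $U$ is a candidate for $O(\Delta^{0.6}\cdot m\Delta^{0.31})=o(\Delta/q^2)$ moves. By Hall's theorem, all moves at all vertices of $Z$ can be made with distinct ends in $U$. The discarded edges form a graph of maximum degree $O(1)$. At each $u\in U$, the amounts by which the loads exceed $\kappa$ still sum to $O(1)$.

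\smallskip\noindent\emph{Step 5: the hub edges.}
At each $u\in U$, discard weight $O(1)$ from its hub edges so that all its loads are at most $\kappa$. Then discard a further fraction $\Delta^{-0.6}$ of every weight on a hub edge. This discards only $o(1)$ more at $u$, and leaves each hub with load at most $\kappa-\Delta^{0.3}$ in every block.

At $u$ we now have a fractional assignment of $O(D)$ hub edges to accepting blocks and to a discard pile. It respects integer capacities: $O(1)$ for the pile, and for each block $\kappa$ minus the number of its ordinary edges at $u$. By the integrality of flow polytopes and Carath\'eodory's theorem, it is a convex combination of at most $\Delta$ integral assignments satisfying the same constraints. Choose one for each $u$ by Lemma~\ref{lem:round}, recording the loads of the hubs. This family has norm $O(\sqrt D)$, so the errors are $O(\sqrt D\log\Delta)<\Delta^{0.3}$.

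Every block is now a bipartite graph of maximum degree at most $\kappa$, and its non-free edges are eligible for its cell. For fixed $i\in[3]$ and $k\in[6]$, the $k$th blocks of the cells $(i,0),\dots,(i,m-1)$ form a chain, with the map $\theta_i$ extended arbitrarily to the hubs. The edges discarded in Steps~4 and~5 are the two remaining sets in the statement.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decomposition}]
Take $U,T,W,A,F_1$ from Lemma~\ref{lem:layers} and apply Lemma~\ref{lem:chains} to every layer. This gives $L=18r$ chains, and $\Delta=h+Lm\kappa$. Let $F_0$ be the union of the $r$ graphs of bounded degree, and let $F_2$ be the union of the $r$ remaining sets of free edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every graph $G$ of maximum degree $\Delta$ is a subgraph of a $\Delta$-regular graph $G^+$. Since $P_G$ divides $P_{G^+}$, we have $\AT(G)\le\AT(G^+)$. For large $\Delta$, Propositions~\ref{prop:decomposition} and~\ref{prop:algebra} give $\AT(G^+)\le\Delta+C$, because $h\ge m^2\ge Cm$. The finitely many other values of $\Delta$ are covered by enlarging $C$, as no variable has degree more than $2\Delta$ in $P_G$.
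\end{proof}

\section{Final remarks}\label{sec:final}

Schauz~\cite{Schauz} proved that the Alon--Tarsi number also bounds the online list chromatic number. Theorem~\ref{thm:main} therefore holds for online list edge-colouring too.

The constant produced by our proof is very large, and we have not tried to reduce it. The bound $\che\le\Delta+1$ remains open. So does the question from~\cite{Noel,CGMN} of whether $\chtt-\chi''$ can equal two, although by Corollary~\ref{cor:total} this difference has a finite maximum over all graphs.

Finally, the construction uses throughout that a vertex of degree $\Delta$ has $\Delta$ distinct neighbours. In particular, this is what makes the clusters in Lemma~\ref{lem:route} large. We do not know whether $\che\le\chi'+O(1)$ holds for all multigraphs.

\end{document}
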